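\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}

\title[Uniform rough controls on tori]
{Uniform rough controls for Schr\"odinger operators on tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\T^d$ be a flat torus of any dimension and let $V\in L^q(\T^d)$, $q>d+1$, be real.
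We prove that solutions of $(i\partial_t+\Delta-V)u=0$ obey
$\|u|_{t=0}\|_{L^2(\T^d)}\le K\|u\|_{L^2(\Omega)}$ for all sets
$\Omega\subset(0,T)\times\T^d$ of positive measure, with a constant which depends on
$\Omega$ \emph{only through its measure}. This gives a uniform cost of control, and
exponential decay under damping which moves arbitrarily in time. The constant is also
uniform on compact sets of potentials, but for $d\ge2$ it need not be uniform on bounded
subsets of $L^\infty$. For $d=2$, $V=0$ and one fixed set $(0,T)\times\omega$ the
inequality is due to Burq--Zworski \cite{BZ}.
\end{abstract}

\maketitle

\section{Introduction}\label{in}

Schr\"odinger waves on a torus can be observed from any nonempty open set
\cite{Ja,AM,BBZ,Bo}. Burq--Zworski \cite{BZ} showed that on $\T^2$ a set of positive
measure is enough, and Le Balc'h--Martin \cite{LM} added bounded potentials.
Burq--Zhu \cite{BZh} conjectured the same for space-time sets in every dimension. On the
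standard torus they showed that this would follow from a Strichartz estimate with no loss
of derivatives. Such estimates have just been announced \cite{P1,P2,P3}, in \cite{P1}
together with observability on arbitrary flat tori. We therefore regard observability from
a \emph{fixed} set as known.

Here we ask whether the shape of the set matters at all. The arguments of \cite{BZ,BZh}
approximate the indicator of the set by continuous functions, so their constants depend on
how well that can be done. They say nothing about sets which oscillate on the scale of the
solution, such as its own sublevel sets. We show that only the measure matters.

Throughout, $\Gamma$ is an arbitrary lattice, $d\ge1$, and
\[
\begin{gathered}
\T^d=\R^d/\Gamma,\qquad |\T^d|=1,\qquad M_T=(0,T)\times\T^d,\\
H=-\Delta+V,\qquad V\in L^q(\T^d;\R),\qquad d+1<q<\infty,
\end{gathered}
\]
where $|\cdot|$ is normalized Haar measure, or its product with $dt$. In particular all
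bounded real potentials are allowed. The control result concerns
\begin{equation}\label{eq:con}
(i\partial_t-H)u=\one_\Omega f,\qquad u|_{t=0}=u_0 .
\end{equation}

\begin{thm}\label{t:con}
For $T,\delta>0$ there is $K=K(\Gamma,V,T,\delta)$ with the following property. For every
measurable $\Omega\subset M_T$ with $|\Omega|\ge\delta$ and every $u_0\in L^2(\T^d)$ there
is $f$ with $\|f\|_{L^2(\Omega)}\le K\|u_0\|_{L^2}$ for which the solution of
\eqref{eq:con} vanishes at $t=T$.
\end{thm}

Because of the uniformity, a damping term may change from one time interval to the next
with no regularity or recurrence:

\begin{thm}\label{t:damp}
For $T,\delta,b>0$ there are $C,c>0$ such that, whenever
\[
0\le a(t,x)\le b,\qquad \int_{jT}^{(j+1)T}\!\!\int_{\T^d}a\,dx\,dt\ge\delta,\quad j=0,1,\dots,
\]
solutions of $(i\partial_t-H+ia)u=0$ satisfy
$\|u(t)\|_{L^2}\le Ce^{-ct}\|u(0)\|_{L^2}$ for $t\ge0$.
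\end{thm}

Both theorems are deduced in \S\ref{HUM} from our main result.

\begin{thm}\label{t:obs}
For $T,\delta>0$ there is $K=K(\Gamma,V,T,\delta)$ such that for all $f\in L^2(\T^d)$ and
all measurable $\Omega\subset M_T$ with $|\Omega|\ge\delta$,
\begin{equation}\label{eq:obs}
\|f\|_{L^2(\T^d)}\le K\|e^{-itH}f\|_{L^2(\Omega)} .
\end{equation}
One constant serves for all $V$ in a compact subset of $L^q(\T^d;\R)$.
\end{thm}

Compactness cannot be replaced by a bound on $\|V\|_{L^\infty}$, even for a fixed open set:
see Proposition \ref{p:ex}.

The dispersive input is the following estimate.

\begin{thm}\label{t:str}
For $2<p<2(d+1)/d$ and $T>0$ there is $C$ such that
\[
\|e^{it\Delta}f\|_{L^p(M_T)}\le C\|f\|_{L^2(\T^d)} .
\]
\end{thm}

We claim no priority for Theorem \ref{t:str}. For $d=1$ it is classical, and \cite{DFGGL}
reaches all $p<6$. For higher dimensions see \cite{P1,P2,P3}. We know those three preprints
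only from titles and excerpts, so the appendix gives an independent proof, and nothing
below relies on them.

\medskip
\noindent{\bf Remarks.}
1. An equivalent form of \eqref{eq:obs} is
\[
\lim_{\eps\to0}\ \sup_{\|f\|_{L^2}=1}\big|\{(t,x)\in M_T:\ |e^{-itH}f(x)|\le\eps\}\big|=0 .
\]
It implies $\|e\|_{L^2}\le C\|e\|_{L^2(\omega)}$ for all eigenfunctions $e$ of $H$, with $C$
depending on $\omega$ only through $|\omega|$. By the Paley--Zygmund inequality, it also
shows that the constant in the estimate $\|f\|_{L^2}\le K\|We^{it\Delta}f\|_{L^2(M_T)}$ of
\cite{BZ} depends on $W$ only through $\|W\|_{L^2}$ and $\|W\|_{L^4}$.

\noindent
2. The closest uniform result known to us is Nazarov's theorem \cite{Na} on series whose
frequencies have boundedly many repeated differences. The space-time frequencies of free
waves have that property for $d=1$, but not on the standard torus for $d\ge2$. Our use of
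translations which barely change a set comes from Amrein--Berthier \cite{AB} and \cite{Na}.

\noindent
3. The proof considers a sequence of counterexamples whose sets are as large as possible.
If these sets oscillate in $x$, the continuity equation confines the frequencies of unobserved
waves to boundedly many slabs. Maximality, however, lets us move an unobserved wave out of each
of these slabs. So the sets do not oscillate in $x$ (\S\ref{obs}), and that case is treated in
\S\ref{loc}.

\noindent
4. The proof gives no explicit bound for $K$. For $V=0$, the cost of fast controls \cite{Mi}
shows that $K\ge e^{c/\delta}$ for small $\delta$. We have not been able to decide whether
$K\le e^{C/\delta}$. For products of intervals, Le Balc'h--Yu \cite{LY} give a $d$-fold
exponential bound.

\section{Observability without oscillations}\label{loc}

Define $p$ by $2/p+1/q=1$, so that Theorem \ref{t:str} applies. We write $\|\cdot\|$ for the
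norm of $L^2(\T^d)$, $\spec f$ for the set of frequencies of $f$ in the dual lattice
$\Gamma^*$, $D=-i\nabla_x$, and $\tau_hf=f(\cdot+h)$. Translations always act on $x$ alone.
A \emph{weight} is a measurable function $a:M_T\to[0,1]$. For $\xi\in\R^d$ put
\[
U_{V,\xi}(t)=e^{-it(|D+\xi|^2+V)},\qquad
Q_{V,\xi,a}(f)=\int_{M_T}a\,|U_{V,\xi}(t)f|^2\,dx\,dt .
\]
The generator is self-adjoint on $H^2$, since $q>\max(2,d/2)$. This section proves

\begin{prop}\label{p:tame}
Let $a_n$ be weights with $\inf_n\int a_n>0$ and
\begin{equation}\label{eq:equi}
\lim_{h\to0}\ \sup_n\|\tau_ha_n-a_n\|_{L^q}=0 .
\end{equation}
Then there is no sequence of unit vectors $f_n$ with $Q_{V,0,a_n}(f_n)\to0$.
\end{prop}

No regularity in time is assumed.

\subsection{Perturbation and localization}
The constants in this subsection are uniform in $\xi$, in the weights, and for potentials in
a bounded subset of $L^q$.

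\begin{lem}\label{l:pert}
We have
\begin{gather}
\|U_{V,\xi}f\|_{L^p(M_T)}\le C\|f\|,\qquad
\sup_{|t|\le T}\|U_{V,\xi}(t)-U_{V',\xi}(t)\|\le C\|V-V'\|_{L^q},\label{eq:pert}\\
|Q_{V,\xi,a}(f)-Q_{V',\xi,a'}(f)|\le C\big(\|V-V'\|_{L^q}+\|a-a'\|_{L^q}\big)\|f\|^2 .
\label{eq:pertQ}
\end{gather}
\end{lem}

\begin{proof}
Since $|U_{0,\xi}(t)f(x)|=|e^{it\Delta}f(x-2t\xi)|$, Theorem \ref{t:str} holds for
$U_{0,\xi}$. By duality and the Christ--Kiselev lemma \cite{CK}, which applies as $p'<p$, its
Duhamel operator maps $L^{p'}(I\times\T^d)$ to $L^p(I\times\T^d)$, uniformly for $|I|\le1$.

Suppose first that the potentials are bounded. Then $u=U_{V,\xi}f$ lies in
$L^p(I\times\T^d)$ by Duhamel's formula and Minkowski's inequality, and
$\|Vu\|_{L^{p'}}\le|I|^{1/q}\|V\|_{L^q}\|u\|_{L^p}$. For short $I$ this term is absorbed, and
iteration gives the first bound. The second follows from it, H\"older's inequality and
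\[
\langle(U_{V,\xi}(t)-U_{V',\xi}(t))f,g\rangle
=-i\int_0^t\langle(V-V')U_{V,\xi}(s)f,U_{V',\xi}(s-t)g\rangle\,ds .
\]
General potentials are reached by truncation and strong resolvent convergence. Finally
\eqref{eq:pertQ} follows from \eqref{eq:pert} and H\"older's inequality.
\end{proof}

Near invariance under an ellipsoid allows localization to the dual ellipsoid:

\begin{lem}\label{l:loc}
Let $B$ be a positive definite symmetric matrix such that
\[
\|\tau_{By}V-V\|_{L^q}+\|\tau_{By}a-a\|_{L^q}\le\eps\quad\text{for }|y|\le1 .
\]
For every unit vector $f$ there is a unit vector $g$ with $\spec g\subset\spec f$,
\[
|B(k-k')|\le2\quad\text{for }k,k'\in\spec g,\qquad
Q_{V,\xi,a}(g)\le Q_{V,\xi,a}(f)+C\eps .
\]
\end{lem}

\begin{proof}
Take $\chi\in C_c^\infty(B(0,1))$ with $\int|\chi|^2=1$ and put $f_\zeta=\chi(BD-\zeta)f$.
Then $\int\|f_\zeta\|^2d\zeta=1$, and Plancherel's theorem in $\zeta$ gives
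\[
\int Q_{V,\xi,a}(f_\zeta)\,d\zeta=(2\pi)^{-d}\int|\hat\chi(y)|^2\,Q_{V,\xi,a}(\tau_{By}f)\,dy .
\]
We have $Q_{V,\xi,a}(\tau_hf)=Q_{\tau_{-h}V,\xi,\tau_{-h}a}(f)$. For $h=By$ this is at most
$Q_{V,\xi,a}(f)+C\eps(1+|y|)$, by \eqref{eq:pertQ} and the triangle inequality. So
$g=f_\zeta/\|f_\zeta\|$ works for some $\zeta$.
\end{proof}

\subsection{Limit problems}
For a subgroup $\Lambda\subset\Gamma^*$ let $V_\Lambda$ be the part of $V$ with frequencies in
$\Lambda$. It is an average of translates of $V$. We define $a_\Lambda$ in the same way, in the
variable $x$. A form $Q$ is \emph{degenerate on $\Lambda$} if its infimum over unit vectors with
spectrum in $\Lambda$ is zero.

The averaged potentials below are familiar from \cite{AM}. The nested localization is taken
from Lindner--Seidel \cite{LS}.

\begin{lem}\label{l:lim}
Let $a_n$ satisfy \eqref{eq:equi}. Let $f_n$ be unit vectors with spectra in a subgroup
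$\Lambda_0$ and $Q_{V,\xi_n,a_n}(f_n)\to0$. Along a subsequence there are $k_n\in\spec f_n$,
a point $\xi$, and a weight $a$ with $\int a=\lim\int a_n$, such that $Q_{V_\Lambda,\xi,a}$ is
degenerate on $\Lambda_0$. Here
\[
\Lambda=\{k\in\Gamma^*:\ k\cdot(\xi_n+k_n)\text{ is bounded}\}.
\]
If all $a_n$ are equal to $b$, then $a=b_\Lambda$.
\end{lem}

\begin{proof}
We may assume $Q_{V,\xi_n,a_n}(f_n)\le2^{-n}$. By \eqref{eq:equi} there is $R_j$, independent
of $n$, such that the error in Lemma \ref{l:loc} with $B=R_j^{-1}I$ is at most $2^{-j}$. Apply
that lemma successively for $j=n,n-1,\dots,1$. We get unit vectors $f_{n,j}$ with
\[
\spec f_{n,1}\subset\dots\subset\spec f_{n,n}\subset\spec f_n,\qquad
Q_{V,\xi_n,a_n}(f_{n,j})\le2^{1-j},
\]
and $\spec f_{n,j}$ has diameter at most $2R_j$. Choose $k_n\in\spec f_{n,1}$. For fixed $j$
the vectors $e^{-ik_n\cdot x}f_{n,j}$ lie in one finite dimensional space. Along a diagonal
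subsequence they converge to unit vectors $g_j$ with spectra in $\Lambda_0$. With
$\zeta_n=\xi_n+k_n$, it remains to arrange that
\begin{equation}\label{eq:conv}
Q_{V,\zeta_n,a_n}(g)\to Q_{V_\Lambda,\xi,a}(g)\quad\text{for every }g,
\end{equation}
since then $Q_{V_\Lambda,\xi,a}(g_j)\le2^{1-j}$.

Pass to a subsequence on which each $k\cdot\zeta_n$ converges or tends to $\pm\infty$. The limit
is additive on $\Lambda$, so it equals $k\cdot\xi$ there for some $\xi$. Put $v_n=\zeta_n-\xi$,
and let $a$ be a weak$*$ limit of $a_n(t,x+2tv_n)$. If $a_n=b$, the Riemann--Lebesgue lemma
gives $a=b_\Lambda$. Up to a factor of modulus one, $(U_{V,\zeta_n}(t)g)(x+2tv_n)$ is the
solution of
\[
i\partial_tw_n=\big(|D+\xi|^2+V(x+2tv_n)\big)w_n,\qquad w_n(0)=g .
\]
So \eqref{eq:conv} follows if $w_n\to w:=U_{V_\Lambda,\xi}g$ in $C([0,T];L^2)$. By
\eqref{eq:pert} it suffices to check this when $V$ is a trigonometric polynomial. Then
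\[
\int_0^tU_{0,\xi}(t-s)\big(V(x+2sv_n)-V_\Lambda\big)w(s)\,ds\to0
\]
uniformly in $t$, again by the Riemann--Lebesgue lemma. Gronwall's inequality finishes the proof.
\end{proof}

\subsection{Reduction of dimension}
We need a uniqueness statement. The use of analyticity in time follows \cite{BZh}.

\begin{lem}\label{l:uc}
If $\int a>0$ and $Q_{V,\xi,a}(f)=0$, then $f=0$.
\end{lem}

\begin{proof}
Let $u=U_{V,\xi}f$. The generator is bounded below, so the Fourier transform in $t$ of
$(t-i)^{-1}u\in L^2(\R\times\T^d)$ is supported in a half-line. A nonzero function in $L^2(\R)$
with that property cannot vanish on a set of positive measure. By Fubini's theorem, $u$ therefore
vanishes on $\R\times\omega$ for some $\omega$ with $|\omega|>0$. Averaging $e^{it\lambda}u$ in
$t$, we find that each eigencomponent $f_\lambda$ of $f$ vanishes on $\omega$.

Regard $g=e^{i\xi\cdot x}f_\lambda$ as a function on $\R^N$, $N=d+2$, independent of the last two
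variables. It solves $\Delta g=(V-\lambda)g$ with $V\in L^{N/2}_{\rm loc}$ and $N\ge3$. An
$H^2_{\rm loc}$ solution of such an equation which vanishes on a set of positive measure has a
zero of infinite order \cite{FG}, and hence vanishes identically \cite{JK}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:tame}]
Call a subgroup $\Lambda_0$ \emph{bad} if some $Q_{V,\xi,a}$ is degenerate on $\Lambda_0$, where
$V=V_{\Lambda_0}\in L^q$ is real, $a=a_{\Lambda_0}$ and $\int a>0$. If the proposition fails,
$\Gamma^*$ is bad by Lemma \ref{l:lim}. Take a bad $\Lambda_0$ of least rank, and unit vectors
$f_n$ with spectra in $\Lambda_0$ and $Q_{V,\xi,a}(f_n)\to0$.

By Lemma \ref{l:uc}, $f_n\to0$ weakly. Changing $f_n$ by $o(1)$, we may assume that
$\dist(0,\spec f_n)\to\infty$. In Lemma \ref{l:lim} the points $k_n\in\Lambda_0$ then tend to
infinity, so $\Lambda_1=\Lambda\cap\Lambda_0$ has smaller rank than $\Lambda_0$. We obtain a
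degenerate form $Q_{V_{\Lambda_1},\xi',a_{\Lambda_1}}$.

This form is the orthogonal sum, over the cosets $k+\Lambda_1$, of the forms
$Q_{V_{\Lambda_1},\xi'+k,a_{\Lambda_1}}$ on functions with spectrum in $\Lambda_1$. The infimum
of their lower bounds is thus zero. A further application of Lemma \ref{l:lim} shows that
$\Lambda_1$ is bad, a contradiction.
\end{proof}

\section{Observability estimate}\label{obs}

Fix $V$ and write $U=U_{V,0}$. Suppose that \eqref{eq:obs} fails for some $\delta>0$, and let
$\alpha>0$ be the supremum of all such $\delta$. There are sets $\Omega_n$ and unit vectors
$f_n$ with
\[
|\Omega_n|\to\alpha,\qquad Q_n(f_n)\to0,\qquad\text{where } Q_n(f):=\int_{\Omega_n}|Uf|^2 .
\]
We keep these sets and pass freely to subsequences. Put
$d_n(h)=|\Omega_n\triangle(\Omega_n+h)|$, a continuous function of $h\in\R^d$.

\begin{prop}\label{p:osc}
We have $\lim_{h\to0}\sup_nd_n(h)=0$.
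\end{prop}

\subsection{Escape from a slab}
A bounded sequence $g_n\in L^2(\T^d)$ is \emph{invisible} if $Q_n(g_n)\to0$. Let $f_n$ be any
invisible sequence of unit vectors and let $h_n\to0$. By \eqref{eq:pert},
$U\tau_{h_n}f_n-\tau_{h_n}Uf_n\to0$ in $L^2(M_T)$. This has two consequences. First,
\begin{equation}\label{eq:max}
\tau_{h_n}f_n\text{ invisible}\quad\Longrightarrow\quad d_n(h_n)\to0 .
\end{equation}
Indeed $Uf_n$ then tends to zero in $L^2$ on $\Omega_n\cup(\Omega_n+h_n)$. This set has measure
$|\Omega_n|+d_n(h_n)/2$, and $\alpha$ is maximal. Second, for fixed $l$ and $|z_n|=1$,
\begin{equation}\label{eq:diff}
g_n=(z_n\tau_{h_n}-1)^lf_n\quad\Longrightarrow\quad
Q_n(g_n)\le C\big(l\,d_n(h_n)\big)^{1/q}\|g_n\|^2+o(1).
\end{equation}
Indeed $Ug_n$ tends to zero in $L^2$ on $\bigcap_{j=0}^l(\Omega_n-jh_n)$. The rest of $\Omega_n$
has measure at most $l\,d_n(h_n)$, and there we use H\"older's inequality and \eqref{eq:pert}.

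\begin{lem}\label{l:esc}
Suppose that $h_n\to0$ and $\liminf d_n(h_n)>0$. Let $c_n\in\R$, $R>0$, and let $f_n$ be invisible
unit vectors. Along a subsequence there are invisible unit vectors $g_n$ with
\[
\spec g_n\subset\{k\in\spec f_n:\ |k\cdot h_n-c_n|>R\}.
\]
\end{lem}

\begin{proof}
Put $A_n=h_n\cdot D-c_n$ and fix $0<\eps<\liminf d_n(h_n)$. It suffices to find, for infinitely
many $n$, a vector $g_n\ne0$ with $\spec g_n\subset\spec f_n$ and
\begin{equation}\label{eq:goal}
Q_n(g_n)\le C\eps^{1/q}\|g_n\|^2,\qquad \|\one_{[-R,R]}(A_n)g_n\|\le\eps\|g_n\| .
\end{equation}
We can then let $\eps\to0$ along a subsequence, delete the frequencies in the slab, and normalize.

Let $s$ be the least positive number with $d_n(sh_n)=\eps$. It is at most $1$, so multiplying
$h_n$ and $c_n$ by it only enlarges the slab. We may thus assume that
\begin{equation}\label{eq:first}
d_n(h_n)=\eps,\qquad d_n(sh_n)\le\eps\quad\text{for }0\le s\le1 .
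\end{equation}
Along a subsequence, the spectral measures of $A_n$ in the states $f_n$ converge to a probability
measure $\sigma$ on $\R\cup\{\infty\}$. Note that $e^{isA_n}=e^{-isc_n}\tau_{sh_n}$.

\emph{Case 1: $\sigma(\{\infty\})=2m>0$.} There are $R_n\to\infty$ such that $f_n$ has mass at
least $m$ in $|A_n|\ge R_n^2$. For $|\lambda|\ge R_n^2$ the mean of $|e^{is\lambda}-1|^2$ over
$0<s<1/R_n$ is at least $2-2/R_n$. So for some $s_n\le1/R_n$ the vector
$g_n=(e^{is_nA_n}-1)f_n$ has $\|g_n\|^2\ge m$. Its part in $|A_n|\le R$ has norm at most
$s_nR\to0$. Now \eqref{eq:diff} and \eqref{eq:first} give \eqref{eq:goal}.

In the other two cases $\sigma(\{\infty\})=0$. Then $e^{is_nA_n}f_n-f_n\to0$ whenever $s_n\to0$,
and \eqref{eq:max} yields
\begin{equation}\label{eq:cont}
\lim_{s\to0}\ \limsup_{n\to\infty}d_n(sh_n)=0 .
\end{equation}
We put $g_n=s^{-l}(e^{isA_n}-1)^lf_n$, with $s$ and $l$ independent of $n$.

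\emph{Case 2: $\sigma$ has unbounded support in $\R$.} The part of $g_n$ in $|A_n|\le R$ has norm
at most $R^l$. By Fatou's lemma,
\[
\liminf_{s\to0}\lim_{n\to\infty}\|g_n\|^2\ge(2R)^{2l}\sigma(\{|\lambda|>2R\}),
\]
and the last factor is positive. Choose $l$ large and then $s$ small. Then \eqref{eq:diff} and
\eqref{eq:cont} give \eqref{eq:goal}.

\emph{Case 3: $\sigma$ has compact support in some $(-b,b)$.} We show that this cannot happen.
Changing $f_n$ by $o(1)$, we may assume $f_n=\one_{[-b,b]}(A_n)f_n$. Then $\|g_n\|\le b^l$ and
$\|g_n-(iA_n)^lf_n\|\le C_{l,b}\,s$. Let $n\to\infty$ and then $s\to0$ in \eqref{eq:diff}. By
\eqref{eq:cont}, $A_n^lf_n$ is invisible for every $l$. The exponential series converges uniformly
in $n$, so $e^{iA_n}f_n$ is invisible. Now \eqref{eq:max} contradicts \eqref{eq:first}.
\end{proof}

\subsection{Elimination of oscillations}
We use a special case of the $\eps$-net theorem \cite{HW}. For $c>0$ there is $m=m(d,c)$ with
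this property: given a Borel probability measure on a Borel set $Y\subset\R^{d+1}$, there is a set of
at most $m$ points of $Y$ which meets every intersection of two closed half-spaces having measure at
least $c$.

\begin{proof}[Proof of Proposition \ref{p:osc}]
Otherwise, along a subsequence, there are $y_n\to0$ with $\inf d_n(y_n)>0$. Since $\alpha$ is
maximal, there is $\gamma>0$ such that $\int_{\Omega_n\cup(\Omega_n+y_n)}|Uv|^2\ge3\gamma$ for large
$n$ and all unit vectors $v$. With $W_n=\one_{\Omega_n+y_n}-\one_{\Omega_n}$ this gives
\begin{equation}\label{eq:W}
\|v\|=1,\quad Q_n(v)\le\gamma\quad\Longrightarrow\quad\int W_n|Uv|^2\ge\gamma .
\end{equation}

\emph{Step 1: the ellipsoid of near invariance.} Put
\[
N_n(h)=|h|+\sup_{|s|\le1}\big(\|\tau_{sh}V-V\|_{L^q}+d_n(sh)^{1/q}\big).
\]
Then $N_n(\sum t_jh_j)\le\sum N_n(h_j)$ when $|t_j|\le1$. Let $0<\eps<1/(d+1)$ be chosen later.
By Carath\'eodory's theorem, $N_n\le(d+1)\eps$ on the convex hull of $\{N_n\le\eps\}$. John's
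theorem for this symmetric convex body gives a positive definite symmetric $B_n$ with
$\|B_n\|\le1$ and
\begin{equation}\label{eq:john}
N_n(B_ny)\le(d+1)\eps\quad(|y|\le1),\qquad N_n(2\sqrt d\,B_ny)>\eps\quad(|y|=1).
\end{equation}
Let $Z_n$ be the set of $k\in\Gamma^*$ for which there is a unit vector $v$ with
\begin{equation}\label{eq:Z}
Q_n(v)\le\gamma,\qquad |B_n(k'-k)|\le2\quad\text{for all }k'\in\spec v .
\end{equation}
For small $\eps$, Lemma \ref{l:loc} shows that
\begin{equation}\label{eq:meet}
\|g\|=1,\quad Q_n(g)\le\gamma/2\quad\Longrightarrow\quad\spec g\cap Z_n\ne\emptyset .
\end{equation}

\emph{Step 2: transport.} This is a velocity averaging argument in the spirit of \cite{GLPS}. Its
constants do not depend on $n$, $k$ or $\eps$. By \eqref{eq:pert} we can fix a real trigonometric
polynomial $V'$ such that replacing $Uv$ by $u=U_{V',0}v$ changes the integral in \eqref{eq:W} by at
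most $\gamma/2$.

Let $k$ and $v$ satisfy \eqref{eq:Z}. The function $w=B_n(D-k)u$ solves the same equation as $u$,
with the source $(B_nDV')u$, and $\|w(0)\|\le2$. By \eqref{eq:pert} and Duhamel's formula, $u$ and
$w$ are bounded in $L^p$ on bounded time intervals. Fix $\psi\in C_c^\infty(\R)$ equal to $1$ on
$[0,T]$ and put $\rho=\psi|u|^2$. The continuity equation reads
\begin{equation}\label{eq:ce}
(\partial_t+2k\cdot\nabla)\rho=-(B_n^{-1}\nabla)\cdot\big(2\psi\operatorname{Re}\bar uw\big)+\psi'|u|^2 .
\end{equation}
Here $\rho$, $\psi\bar uw$ and $\psi'|u|^2$ are bounded in $L^{p/2}(\R\times\T^d)$.

Take an even $\chi\in C_c^\infty((-1,1);[0,1])$ equal to $1$ near $0$. For frequencies
$(\omega,\eta)$ dual to $(t,x)$ put
\[
\omega'=(\omega+2k\cdot\eta)/R,\qquad\eta'=B_n^{-1}\eta,\qquad
\pi=\chi(\omega'/\langle\eta'\rangle),
\]
and let $\Pi$ be the multiplier with symbol $\pi$. The functions $\pi$, $(1-\pi)\eta'/\omega'$ and
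$(1-\pi)/\omega'$ are fixed smooth Mikhlin symbols in $(\omega',\eta')$. Multiplier norms are
invariant under linear changes of variables, and pass to $\R\times\T^d$ by de Leeuw's theorem
\cite{dL}. So these multipliers are uniformly bounded on each $L^s$, $1<s<\infty$. Hence
\eqref{eq:ce} gives $\|(1-\Pi)\rho\|_{L^{p/2}}\le C/R$, and
\[
\gamma/2\le\int W_n\rho\le C/R+C\|\Pi W_n\|_{L^q}.
\]
Fix $R$ large. Since $\Pi W_n$ is bounded in $L^{2q}$, interpolation bounds its $L^2$ norm from
below. Let $\mu_n$ be the measure $|\widehat W_n|^2$ on $\R\times\Gamma^*$, normalized to have mass
$\|W_n\|_{L^2}^2\le T$. We have found $c>0$ such that
\begin{equation}\label{eq:res}
\mu_n\{|\omega+2k\cdot\eta|\le R\langle B_n^{-1}\eta\rangle\}\ge2c\qquad\text{for all }k\in Z_n .
\end{equation}

\emph{Step 3: covering by slabs.} We have
$|\widehat W_n|=|e^{iy_n\cdot\eta}-1|\,|\widehat\one_{\Omega_n}|$. Also, the mean of
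$|e^{i\eta\cdot B_ny}-1|^2$ over $|y|\le1$ is bounded below when $|B_n\eta|>1$. Therefore
\[
\mu_n\{|\eta|\le|y_n|^{-1/2}\}\le T|y_n|,\qquad
\mu_n\{|B_n\eta|>1\}\le C\sup_{|y|\le1}d_n(B_ny)\le C\eps^q .
\]
We now fix $\eps$ so small that, for large $n$, these two sets have total measure less than $c$.
To every other $(\omega,\eta)$ we associate
\[
h=\frac{\eta}{|B_n^{-1}\eta|},\qquad b=-\frac{\omega}{2|B_n^{-1}\eta|}.
\]
From $|\eta|^2\le|B_n\eta|\,|B_n^{-1}\eta|$ we get
\begin{equation}\label{eq:h}
|h|\le|y_n|^{1/2},\qquad|B_n^{-1}h|=1 .
\end{equation}
As $|B_n^{-1}\eta|\ge1$, the inequality in \eqref{eq:res} implies $|k\cdot h-b|\le R$. So for each
$k\in Z_n$ the set $\{(h,b):|k\cdot h-b|\le R\}$ has image measure at least $c$. The $\eps$-net
theorem gives $m$, independent of $n$, and pairs $(h_n^j,b_n^j)$ obeying \eqref{eq:h}, such that
\[
Z_n\subset\bigcup_{j=1}^m\{k:\ |k\cdot h_n^j-b_n^j|\le R\}.
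\]

Since $h_n^j\to0$, \eqref{eq:john} provides, for large $n$, numbers $|s_n^j|\le2\sqrt d$ with
$d_n(s_n^jh_n^j)\ge(\eps/2)^q$. Apply Lemma \ref{l:esc} $m$ times in succession, with the data
$s_n^jh_n^j$, $s_n^jb_n^j$ and $2\sqrt d\,R$. Spectra only shrink, so we end with invisible unit
vectors whose spectra miss $Z_n$. This contradicts \eqref{eq:meet}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:obs}]
By Proposition \ref{p:osc} the weights $\one_{\Omega_n}$ satisfy \eqref{eq:equi}. This contradicts
Proposition \ref{p:tame}, so \eqref{eq:obs} holds for every $\delta>0$. By \eqref{eq:pertQ}, if $K$
works for $V$ then $2K$ works in an $L^q$ neighbourhood of $V$. That gives uniformity on compact sets.
\end{proof}

\subsection{Dependence on the potential}
An oscillating potential can couple two crossing beams so that neither of them spreads.

\begin{prop}\label{p:ex}
Let $d\ge2$, $\Gamma=(2\pi\Z)^d$, and $\omega=\{x_1\notin I,\ x_2\notin I\}$, where $I$ is a closed
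arc of positive length. There are real $V_N\in C^\infty(\T^d)$, bounded in $L^\infty$, and unit
vectors $f_N$, such that for every $T$
\[
\|U_{V_N,0}f_N\|_{L^2((0,T)\times\omega)}\le C_T/N .
\]
\end{prop}

\begin{proof}
Take a real $\psi\in C_c^\infty(I)$ of norm one in $L^2(\T^1)$ and put
\begin{gather*}
G=\psi''(x_1)\psi(x_2)+\psi(x_1)\psi''(x_2)-\langle\psi'',\psi\rangle\psi(x_1)\psi(x_2),\\
V_N=2G\cos N(x_1-x_2),\qquad u_N=\psi(x_1)e^{iNx_2}+\psi(x_2)e^{iNx_1}.
\end{gather*}
Then $u_N=0$ on $\omega$ and $\|u_N\|^2\to2$. The function $G\psi(x_2)-\psi''(x_1)$ has mean zero in
$x_2$, so it equals $\partial_{x_2}\beta$ for a smooth periodic $\beta$. Write $(\leftrightarrow)$
for the preceding terms with $x_1$ and $x_2$ exchanged. A direct computation gives
\[
(-\Delta+V_N-N^2)u_N=(\partial_{x_2}\beta)e^{iNx_2}+G\psi(x_1)e^{iN(2x_2-x_1)}+(\leftrightarrow).
\]
With
\[
r_N=\frac{\beta}{2iN}e^{iNx_2}-\frac{G\psi(x_1)}{4N^2}e^{iN(2x_2-x_1)}+(\leftrightarrow)
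\]
we get $\|r_N\|+\|(-\Delta+V_N-N^2)(u_N+r_N)\|\le C/N$. By Duhamel's formula,
$\|U_{V_N,0}(t)u_N-e^{-itN^2}u_N\|\le C(1+|t|)/N$. We take $f_N=u_N/\|u_N\|$.
\end{proof}

\section{The HUM method: proofs of Theorems \ref{t:con} and \ref{t:damp}}\label{HUM}

The arguments are the usual ones, with the constants kept in view.

\begin{proof}[Proof of Theorem \ref{t:con}]
Define $S:L^2(\T^d)\to L^2(\Omega)$ by $Sv=(e^{-itH}v)|_\Omega$. Theorem \ref{t:obs} says that
$S^*S\ge K^{-2}$. The solution of \eqref{eq:con} satisfies $u(T)=e^{-iTH}(u_0-iS^*f)$. So
$f=-iS(S^*S)^{-1}u_0$ gives $u(T)=0$, and
$\|f\|^2_{L^2(\Omega)}=\langle(S^*S)^{-1}u_0,u_0\rangle\le K^2\|u_0\|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:damp}]
The set $\Omega=\{a\ge\delta/(2T)\}\cap M_T$ has measure at least $\delta/(2b)$. Put
$v=e^{-itH}u(0)$ and $E=\|a^{1/2}u\|_{L^2(M_T)}$. Duhamel's formula gives
$\|u(t)-v(t)\|\le\sqrt{bT}\,E$ on $[0,T]$, so $\|a^{1/2}v\|_{L^2(M_T)}\le(1+bT)E$. By Theorem
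\ref{t:obs}, $\|u(0)\|\le C'E$ with $C'$ independent of $a$. Hence
\[
\|u(T)\|^2=\|u(0)\|^2-2E^2\le(1-2/C'^2)\|u(0)\|^2 .
\]
The same constant works on every interval $[jT,(j+1)T]$, and $\|u(t)\|$ is nonincreasing.
\end{proof}

\section*{Appendix}
\renewcommand{\thesection}{A}
\refstepcounter{section}

We prove Theorem \ref{t:str}. The induction on dimension follows Bourgain--Guth \cite{BG} and
Bourgain--Demeter \cite{BD}. The statement carried through it is a relative of refined decoupling
\cite{GIOW}. Notation in this appendix is independent of the main text.

Put $n=d+1$ and $r=p/2$, so that $1<r<n/d\le2$. Functions live on $\R^n\ni z=(t,x)$. A \emph{cap} is
a closed ball $\theta=B(\xi_\theta,\rho_\theta)\subset\R^d$. A finite family of caps is
\emph{separated} if the dilates $2n\theta$ are disjoint. Fix $\Lambda\ge1$. Functions
$F_\theta\in L^p$ are \emph{adapted} if their spectra lie in
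\[
\{(\omega,\xi):\ \xi\in\theta,\ |\omega+|\xi|^2|\le\Lambda\rho_\theta^2\}.
\]
Given weights $m_\theta>0$, put
\[
[F]=\Big(\sum m_\theta\Big)^{1/r'}\Big(\sum m_\theta^{1-r}\|F_\theta\|_p^p\Big)^{1/r}.
\]
By H\"older's inequality, the sum of $[F]$ over disjoint subfamilies is at most $[F]$. In particular
$\sum\|F_\theta\|_p^2\le[F]$, with equality for $m_\theta=\|F_\theta\|_p^2$.

We write $u\le v+O_r(\eps)$ for $\|(u-v)_+\|_r\le\eps$. A weighted family has \emph{property
$P(A,\kappa)$} if there are positive measures $\nu_\theta$ of mass at most $A$ such that, for all
adapted functions,
\[
\Big|\sum F_\theta\Big|^2\le\sum|F_\theta|^2*\nu_\theta+O_r(\kappa[F]).
\]
A class of families is \emph{tame} if for each $\kappa>0$ there is $A$ such that all its members, with
all weights, have $P(A,\kappa)$. Unions of boundedly many members of a tame class form a tame class.
Members of a tame class satisfy, with a uniform $K$,
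\begin{equation}\label{eq:dec}
\Big\|\sum F_\theta\Big\|_p^2\le K\sum\|F_\theta\|_p^2 .
\end{equation}

\begin{prop}\label{p:dec}
For each $d$, $r$ and $\Lambda$, the separated families form a tame class.
\end{prop}

This implies Theorem \ref{t:str}. Let $f=\sum c_ke^{ik\cdot x}$ be a finite sum. Take a Schwartz
function $\psi$ with compact spectrum and $|\psi|\ge1$ on $[0,T]\times[0,1]^d$. For large $R$ the
functions $c_ke^{i(k\cdot x-t|k|^2)}\psi(t,x/R)$ are adapted to separated caps centred at the points
$k$, with radius and $\Lambda$ depending only on $\Gamma$ and $\psi$. Apply \eqref{eq:dec}, divide by
$R^{2d/p}$, and let $R\to\infty$.

For $d=0$ there is at most one cap and the proposition is trivial. We assume it in dimension $d-1$.

\subsection*{Caps near a hyperplane}

\begin{lem}\label{l:slab}
Fix $C_0$. The separated families with $\dist(\xi_\theta,H)\le C_0\rho_\theta$ for all $\theta$ and
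some hyperplane $H$ form a tame class.
\end{lem}

\begin{proof}
After a rotation and a Galilean transformation, $H=\{\xi_d=0\}$. For fixed $x_d$ the functions are
adapted to the projected caps, with a larger $\Lambda$. If those caps are separated, we apply the
inductive hypothesis for each $x_d$ and integrate its $r$-th power. This covers the caps with
$|\xi_{\theta,d}|\le2\rho_\theta$.

Sort the other caps into layers $2^j\le|\xi_{\theta,d}|<2^{j+1}$. In a layer all radii are comparable
to $2^j$, so it splits into boundedly many families with separated projections. Thus layers form a
tame class. The sum $F_j$ over a layer has spectrum in $2^{j-1}\le|\xi_d|\le2^{j+2}$.

We now work in the variable $x_d$. Write $F_j=F_j*\psi_j$ with $\psi_j=2^j\psi(2^j\cdot)$, where
$\psi$ is even and $\hat\psi\in C_c^\infty(\R\setminus0)$. Put
$\varphi_j(y)=2^j\langle2^jy\rangle^{-2}$. Let $I\ni x_d$ be a dyadic interval of length $2^{-l}$
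with Haar function $h_I=\pm1$. The function $\psi_j*h_I/|I|$ has $L^1$ norm at most $C2^{-|j-l|}$
and is bounded by $C\varphi_{\min(j,l)}(x_d-\cdot)$. Two applications of Cauchy--Schwarz show that
the dyadic square function $S$ of $F=\sum F_j$ satisfies
\[
S^2\le\sum_j|F_j|^2*\nu_j,\qquad\nu_j=C\sum_l2^{-|j-l|/2}\varphi_{\min(j,l)} .
\]
The dyadic maximal function obeys $\|F^*\|_p\le C\|S\|_p$ and
$|\{F^*>2\lambda,S\le\gamma\lambda\}|\le C\gamma^2|\{F^*>\lambda\}|$; see \cite{Bu}. Summing over
dyadic $\lambda$ gives $\int_{|F|^2>AS^2}|F|^p\le CA^{-1}\int S^p$. After integration in the other
variables,
\[
|F|^2\le A\sum|F_j|^2*\nu_j+O_r\Big(CA^{-1/r}\sum\|F_j\|_p^2\Big).
\]
By \eqref{eq:dec} for the layers, the last sum is at most $C[F]$. Take $A$ large, and then insert
$P(A',\kappa/A)$ for each layer. The total error is at most $C(A^{-1/r}+\kappa)[F]$.
\end{proof}

The next lemma uses the argument of the same-type lemma of B\'ar\'any--Valtr \cite{BV}. The
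\emph{cells} of a finite set of hyperplanes are the components of its complement.

\begin{lem}\label{l:arr}
For $\delta>0$ and a finitely supported probability measure $m$ on $\R^d$ there is a nonempty set of
at most $C(d,\delta)$ hyperplanes such that the cells met by any one hyperplane have total mass at
most $\delta$.
\end{lem}

\begin{proof}
Start with $K_0=\dots=K_d=\R^d$, and go through the partitions of $\{0,\dots,d\}$ into two nonempty
parts. For each, take a ham sandwich hyperplane for the restrictions of $m$ to $K_1,\dots,K_d$. One
of its closed sides carries at least half of $m(K_0)$. Intersect $K_i$ with that side if $i$ is in the
same part as $0$, and with the other closed side otherwise. At the end $m(K_i)\ge c=2^{-2^d}$.

By Radon's theorem, no hyperplane $H$ meets the interiors of all the $K_i$. Each cell lies in the
interior of $K_i$ or misses $K_i$. So the cells met by $H$ have mass at most $1-c$. Repeat the
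construction for the restriction of $m$ to each cell, keeping all hyperplanes. After $l$ rounds the
mass is at most $(1-c)^l$.
\end{proof}

\subsection*{Transverse caps}
Put $Y_\tau=(1,2\xi_\tau)/\rho_\tau$. Caps $\tau_0,\dots,\tau_d$ are \emph{transverse} if the
$Y_{\tau_i}$ form a basis of $\R^n$ whose dual basis satisfies $|\ell_i(0,x)|\le c_0|x|$. The small
constant $c_0=c_0(d,r)$ is fixed in the next proof, which uses heat flow in the manner of
Bennett--Carbery--Tao \cite{BCT}.

\begin{lem}\label{l:broad}
For $\eps>0$ there is $A$ with the following property. Let $\tau_0,\dots,\tau_d$ be transverse, and let
$\lambda_i$ be probability measures. Let $\Theta_i$ be separated families of caps inside $\tau_i$, each
satisfying \eqref{eq:dec} with constant $K\ge1$. There are positive measures $\nu_\theta$ of mass at
most $A$ such that, for all adapted functions,
\[
\min_i\Big|\sum_{\theta\in\Theta_i}F_\theta\Big|^2*\lambda_i
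\le\sum|F_\theta|^2*\nu_\theta+O_r(\eps K\Sigma),\qquad\Sigma=\sum\|F_\theta\|_p^2 .
\]
\end{lem}

\begin{proof}
Write $\tau_i=B(\xi_i,\rho_i)$. Give $\R^n$ the metric in which the $Y_{\tau_i}$ are orthonormal. Let
$\partial_i$ be the derivative along $Y_{\tau_i}$, $P_s$ the heat semigroup, and
$\square=\partial_s-\sum\partial_i^2$.

\emph{Step 1: conservation laws.} Let $\pi_i$ be $\lambda_i$ convolved with the probability measure on
$\{t=0\}$ of density $c\rho_i^d\langle\rho_ix\rangle^{-n}$. For $f$ with spatial spectrum in $\tau_i$ put
\begin{gather*}
g_i[f]=|f|^2*\pi_i,\qquad
e_i[f]=-2\rho_i^{-1}\big(0,\operatorname{Re}\bar f(D-\xi_i)f\big)*\pi_i,\\
\sigma_i[f]=2\rho_i^{-1}\operatorname{Im}\big(\bar f(i\partial_t+\Delta)f\big)*\pi_i .
\end{gather*}
Then, with $c_1=C_dc_0$,
\begin{equation}\label{eq:law}
\partial_ig_i[f]=\dv e_i[f]+\sigma_i[f],\qquad|f|^2*\lambda_i\le Cg_i[f],\qquad|e_i[f]|\le c_1g_i[f].
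\end{equation}
For the inequalities, reproduce $f$ and $\rho_i^{-1}(D-\xi_i)f$ by spatial convolution of $f$ with
Schwartz kernels at scale $1/\rho_i$. Then use Cauchy--Schwarz,
$\langle x\rangle^{-n}*\langle x\rangle^{-n}\le C\langle x\rangle^{-n}$, and transversality.

Let $\Theta_{ij}$ consist of the $\theta\in\Theta_i$ with $2^{-j-1}<\rho_\theta/\rho_i\le2^{-j}$. Put
\[
F_{ij}=\sum_{l\ge j}\sum_{\theta\in\Theta_{il}}F_\theta,\qquad s_{ij}=8^j\rho_i^{-2},\qquad j_0\le j\le j_1,
\]
where $j_0$ will be large and $F_{i,j_1+1}=0$ for all $i$. At most $n2^{dj_0}$ caps have $j<j_0$. By
Cauchy--Schwarz they can be included in the first term on the right of the lemma. So it suffices to
estimate $\min_ig_i[F_{ij_0}]$.

The functions $(i\partial_t+\Delta)F_\theta$ are adapted, with norms at most
$C\rho_\theta^2\|F_\theta\|_p$. So \eqref{eq:dec} gives $\|\sigma_i[F_{ij}]\|_r\le C4^{-j}\rho_iK\Sigma$.
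The cross terms
\[
\varrho_{ij}=(g_i,e_i)[F_{ij}]-(g_i,e_i)[F_{i,j+1}]-\sum_{\theta\in\Theta_{ij}}(g_i,e_i)[F_\theta]
\]
have $L^r$ norm at most $CK\Sigma$. Their frequencies have length at least $2^{-j-1}\rho_i$, also in the
new metric. On functions with frequencies of length at least $R$, the $L^r$ norm of $P_s$ is at most
$C/(R^2s)$. Hence $\|P_{s_{ij}/2}\varrho_{ij}\|_r\le C2^{-j}K\Sigma$. For $2^{-j_0/4}\le\delta<1$ put
\[
w=\delta\sum_ig_i[F_{ij_0}]+\sum_{i,j}\Big(|P_{s_{ij}/2}\varrho_{ij}|+2^{j/4}s_{ij}^{1/2}|\sigma_i[F_{ij}]|\Big),
\]
and add a tiny Gaussian to make $w$ positive. Then $\|w\|_r\le C\delta K\Sigma$.

For $s_{i,j-1}<s<s_{ij}$ define
\[
w_s=P_sw,\quad g_i=P_sg_i[F_{ij}]+w_s,\quad e_i=P_se_i[F_{ij}],\quad\sigma_i=P_s\sigma_i[F_{ij}].
\]
Here the first interval, $j=j_0$, starts at $0$ and the last, $j=j_1+1$, extends to $\infty$. We have
\begin{equation}\label{eq:cone}
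w_s\le g_i\le Cw_s/\delta,\qquad|e_i|\le c_1g_i,\qquad|\sigma_i|^2\le2^{-j/2}s_{ij}^{-1}w_s^2 .
\end{equation}
The upper bound for $g_i$ uses $P_sg_i[F_{ij}]\le P_sg_i[F_{ij_0}]+\sum_{l<j}|P_s\varrho_{il}|$, and the
kernel bound $P_{s'}\le2^{n/2}P_s$ for $s/2\le s'\le s$.

\emph{Step 2: a supersolution.} Fix $a>0$ with $r+a<n/d$. Put
\[
b_i=e_i/g_i,\quad v_i=\nabla\log g_i,\quad E_i=(\sigma_i+\partial_iw_s)/g_i,\quad
L=\frac1n\sum\log g_i-N\sum|b_i|^2 .
\]
From $\square\log g_i=|v_i|^2$ and $\square b_i=2(v_i\cdot\nabla)b_i$ we get
\[
\square L\ge(1/n-4Nc_1^2)|v|^2+N|\nabla b|^2 .
\]
By \eqref{eq:law}, the $i$-th component of $v_i$ is $\dv b_i+b_i\cdot v_i+E_i$. The $i$-th component of
$\sum_lv_l$ has only $d$ other terms. Therefore
\[
|\nabla L|\le\frac{\sqrt d+c_1}{n}|v|+(1+2Nc_1)|\nabla b|+|E| .
\]
Since $(r+a)d/n^2<1/n$, we can fix $N$ large and then $c_0$ small so that
$\square L-(r+a)|\nabla L|^2\ge-C|E|^2$. Let
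\[
\Phi=e^L,\qquad\Psi(\Phi,h)=\Phi^{r+a}(\Phi+h)^{-a},\quad h\ge0 .
\]
As a function of $L$, $\Psi$ satisfies $0\le\Psi'\le(r+a)\Phi^r$ and $\Psi''\le(r+a)\Psi'$. So
$\square\Psi\ge-C\Phi^r|E|^2$ for constant $h$. By \eqref{eq:cone},
$\Phi^rg_i^{-2}\le C\delta^{-rd/n}w_s^{r-2}$. Also $\square w_s^r=-r(r-1)w_s^{r-2}|\nabla w_s|^2$. Thus
\begin{equation}\label{eq:super}
\square\big(\Psi(\Phi,h)-C\delta^{-rd/n}w_s^r\big)\ge-C\delta^{-rd/n}w_s^{r-2}\sum|\sigma_i|^2 .
\end{equation}

\emph{Step 3: summation over scales.} Put
\[
H_{ij}=P_{s_{ij}}\sum_{\theta\in\Theta_{ij}}g_i[F_\theta],\qquad
\cH_s=\sum_{s_{ij}>s}P_{s_{ij}-s}H_{ij},\qquad I(s)=\int\Psi(\Phi,A\cH_s)\,dz .
\]
Note that $\|\cH_s\|_r\le\sum\|H_{ij}\|_r\le\Sigma$.

Suppose $[s,s']$ contains none of the $s_{ij}$. Then $\cH_s=P_{s'-s}\cH_{s'}$. As $\Psi$ is convex in $h$,
\[
I(s)\le\iint\Psi\big(\Phi(s,z),A\cH_{s'}(z')\big)P_{s'-s}(z-z')\,dz\,dz' .
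\]
For fixed $z'$ apply \eqref{eq:super} and the maximum principle for bounded functions. This gives
\[
I(s)\le I(s')+C\delta^{-rd/n}\Big(\|w_s\|_r^r-\|w_{s'}\|_r^r+\int_s^{s'}\!\!\int w_u^{r-2}\sum|\sigma_i|^2\,dz\,du\Big).
\]
By \eqref{eq:cone} these errors add up, over all intervals, to at most $C\delta^{-rd/n}\|w\|_r^r$.

At $s=s_{ij}$, move $(g_i,e_i,\cH)$ linearly from its value just after that time to its value just
before. Coinciding times are treated one at a time. The first two conditions in \eqref{eq:cone} persist,
and $\cH$ increases by $H_{ij}$. The gradient of $L$ in $(g_i,e_i)$ is at most $C/(\delta\Phi)$. So the
derivative of $\Psi$ along the segment is at most
\[
\Psi\Big(\frac{C(H_{ij}+|P_s\varrho_{ij}|)}{\delta\Phi}-\frac{aAH_{ij}}{\Phi+A\cH}\Big).
\]
Let $A\ge2C/(a\delta)$. Where $\cH\le a\delta\Phi/(2C)$, the terms containing $H_{ij}$ have a nonpositive
sum. Elsewhere $\Psi/\Phi\le C_\delta A^{-a}\cH^{r-1}$. Hence
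\[
I(s_{ij}-)\le I(s_{ij}+)+C_\delta\big(A^{-a}\Sigma^{r-1}\|H_{ij}\|_r+2^{-j}\|w\|_r^{r-1}K\Sigma\big).
\]
After the last time, $\Phi=w_s$ and $I\le\|w\|_r^r$. Altogether
\[
I(0)\le\big(C\delta^{r/n}+C_\delta A^{-a}+C_\delta2^{-j_0}\big)(K\Sigma)^r .
\]
Where $\min_ig_i[F_{ij_0}]>A\cH_0$, the integrand of $I(0)$ is at least $c\min_ig_i[F_{ij_0}]^r$. The
function $A\cH_0$ has the form required in the lemma. Choose $\delta$ small, and then $A$ and $j_0$ large.
\end{proof}

\subsection*{The inductive step}
Let $\Theta$ be separated, with $\sum m_\theta=1$. Apply Lemma \ref{l:arr} to the masses $m_\theta$ placed
at the centres, with $\delta$ to be fixed. Let $D(\xi)$ be the distance to the resulting hyperplanes, and
fix $b<\min(c_0/2,1/(32n))$. The caps with $\rho_\theta>bD(\xi_\theta)$ form a family $\Theta^\partial$.
For fixed $\delta$ these families form a tame class, by Lemma \ref{l:slab}.

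Go through the other caps in order of decreasing $D(\xi_\theta)$. If $\xi_\theta$ is within
$bD(\xi_\tau)$ of a centre $\xi_\tau$ already selected, assign $\theta$ to one such $\tau$. Otherwise
select $\xi_\theta$ as a new centre and assign $\theta$ to it. Put $\tau=B(\xi_\tau,2bD(\xi_\tau))$, and
let $m_\tau$ be the total weight assigned to $\tau$. Each $\tau$ contains its caps and lies in one cell.
Since $D$ is $1$-Lipschitz, neighbouring balls have comparable radii, and the balls $2\tau$ split into
$C_d$ separated families.

A \emph{slab} is a set $\{\tau:\dist(\xi_\tau,H)\le\rho_\tau/c_0\}$, with $H$ a hyperplane. Then $H$ meets
the cell of each member, so every slab has weight at most $\delta$.

A nonempty set of $\tau$'s with no transverse tuple lies in a slab determined by at most $n$ of its
members. Indeed, if the $Y_\tau$ do not span $\R^n$, the centres lie in a hyperplane chosen from a basis
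of their span. If they do span, take a basis of maximal determinant. Its dual basis satisfies
$|\ell_i(Y_\tau)|\le1$ on the whole set, and some $\ell_i$ has spatial gradient larger than $c_0$. Take
$H=\{\xi:\ell_i(1,2\xi)=0\}$.

Let $\chi\in C_c^\infty((-2,2))$ equal $1$ on $[-1,1]$. Define
\[
\hat\phi_\tau=\chi\Big(\frac{|\xi-\xi_\tau|}{\rho_\tau}\Big)\chi\Big(\frac{\omega+|\xi|^2}{\Lambda\rho_\tau^2}\Big),
\qquad\cS f=\sum\phi_\tau*f_\tau\quad\text{for arbitrary }f_\tau\in L^p .
\]
The norm $\|\phi_\tau\|_1$ does not depend on $\tau$, and $\phi_\tau*f_\tau$ is adapted to $2\tau$.
Lemma \ref{l:slab} gives two facts.
\begin{enumerate}
\item[(a)] For $\eps>0$ there are $A=A(\eps,\delta)$ and probability measures $\nu_\tau$ such that
$|\cS f|^2\le A\sum|f_\tau|^2*\nu_\tau+O_r(\eps[f])$ for all $f$.
\item[(b)] If $f_\tau=0$ outside a slab, then $\|\cS f\|_p^2\le C_*\sum\|f_\tau\|_p^2$, where $C_*$ does
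not depend on $\delta$.
\end{enumerate}
Let $\bar m_\tau$ be the weights $m_\tau$ normalized to have sum one, and let $\bar\delta$ be the largest
$\bar m$-weight of a slab.

\begin{lem}\label{l:narrow}
For $\eps>0$ there are $A=A(\eps,\delta)$ and probability measures $\lambda_\tau$ such that, for all $f$,
with $G_\tau=|f_\tau|^2/\bar m_\tau$,
\begin{gather*}
|\cS f|^2\le A\beta+O_r\big((3C_*\bar\delta^{1/r'}+\eps)[f]\big),\\
\beta=\sum_{(\tau_0,\dots,\tau_d)\ \mathrm{transverse}}\bar m_{\tau_0}\cdots\bar m_{\tau_d}\,\min_iG_{\tau_i}*\lambda_{\tau_i}.
\end{gather*}
\end{lem}

\begin{proof}
Normalize so that $[f]^r=\sum\bar m_\tau\int G_\tau^r=1$. We choose parameters in this order, independently
of $f$. Take $A_0,\nu_\tau^0$ from (a) with error $\eps$. Take $\eta$ small, and then $M$ with
$(M+1)^n(1-\eta^{r'})^{M-n}\le\eta$. Take $A_1,\nu_\tau^1$ from (a) with error $4^{-M}\eps$. Finally take
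$J$ large and put $\eta'=\eta^2e^{-J}M^{-n}$.

Let $\nu_\tau$ be the mean of $\nu_\tau^0$, $\nu_\tau^1$ and a Gaussian probability measure, and let
$\check\nu_\tau$ be its reflection. Put
\begin{gather*}
\mu=\sum\bar m_\tau\nu_\tau*\check\nu_\tau,\qquad R=\sum_{k\ge0}2^{-k-1}\mu^{*k},\qquad\lambda_\tau=\nu_\tau*R,\\
\cG_\tau=G_\tau*\lambda_\tau,\qquad\cG=\Big(\sum\bar m_\tau(G_\tau*\nu_\tau)^r\Big)^{1/r}*R,\qquad Z=\{\beta>\eta'\cG\}.
\end{gather*}
Then $\cG>0$, $\|\cG\|_r\le1$, $\sum\bar m_\tau\cG_\tau^r\le\cG^r$ and $G_\tau*\nu_\tau\le2\cG_\tau$. Also
$\cG*\mu\le2\cG$ and $\cG_\tau*\mu\le2\cG_\tau$.

\emph{Step 1: a random partition of $\R^n$.} Draw $\tau_1,\dots,\tau_M$ independently with law $\bar m$.
Independently, draw $\vartheta$ with $\log(\eta/\vartheta)$ uniform on $[0,J]$. Put
\[
S(z)=\{\tau:\cG_\tau(z)>\vartheta\cG(z)\},\qquad O(z)=\{j:\tau_j\in S(z)\},\qquad X_O=\{z:O(z)=O\}.
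\]
If $\{\tau_j:j\in O\}$ is nonempty and has no transverse tuple, let $T_O$ be a slab containing it,
determined by at most $n$ of its members. Otherwise let $T_O=\emptyset$. Put
\[
\alpha(z)=\sum_{\tau\notin T_{O(z)}}\bar m_\tau\cG_\tau(z)\le\big(\eta+\bar m(S(z)\setminus T_{O(z)})^{1/r'}\big)\cG(z).
\]

Fix $z\notin Z$ and $\vartheta$. The probability that $S(z)$ contains a transverse tuple of samples is at
most $M^n\eta'/\vartheta\le\eta$. If it contains none, then no sample lies in $S(z)\setminus T_{O(z)}$.
There are at most $(M+1)^n$ choices of the samples which determine $T_{O(z)}$. For each choice, the other
samples all miss a set of weight more than $\eta^{r'}$ with probability at most $(1-\eta^{r'})^{M-n}$.
Hence $\E\,\alpha\le C\eta\cG$ outside $Z$.

Consider the measure $(\cG(z)\cG(z+y))^{r/2}dz\,d\mu(y)$. It has mass at most one and is symmetric in $z$
and $z+y$. Let $\ell$ be the mass it gives to $\{O(z)\ne O(z+y)\}$. If $g>0$ and $g*\mu\le2g$, then
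$\mu\{y:g(z+y)>Jg(z)\}\le2/J$. By Cauchy--Schwarz and symmetry, $g(z+y)/g(z)\in[1/J,J]$ outside a set of
mass $CJ^{-1/2}$. Apply this to $\cG$ and to the nonzero $\cG_{\tau_j}$. Outside the exceptional sets,
$\vartheta$ separates the two values of $\cG_{\tau_j}/\cG$ with probability at most $2J^{-1}\log J$. So
$\E\,\ell\le CMJ^{-1/2}$. With $h=\cG^{r-1}$, we fix an outcome for which
\begin{equation}\label{eq:out}
\int_{Z^c}h\alpha\le C\eta,\qquad\ell\le CMJ^{-1/2}.
\end{equation}

\emph{Step 2: cutoffs.} Put
\[
\chi_{\tau O}=\frac{(h\one_{X_O})*\check\nu_\tau}{h*\check\nu_\tau},\qquad
H_O=\sum_\tau\bar m_\tau(\chi_{\tau O}G_\tau)*\nu_\tau,\qquad\mathcal L=\sum_O\int_{X_O^c}hH_O .
\]
Then $\sum_O\chi_{\tau O}=1$ and $\sum_OH_O\le2\cG$. The function
\[
q_\tau=\sum_{O\ne O'}\big((h\one_{X_O})*\check\nu_\tau\big)\big((h\one_{X_{O'}})*\check\nu_\tau\big)
\]
is at most $(h*\check\nu_\tau)^2$. H\"older's inequality, and Jensen's inequality with $r'/2\ge1$, give
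\begin{equation}\label{eq:leak}
\mathcal L=\sum\bar m_\tau\int\frac{G_\tau q_\tau}{h*\check\nu_\tau}
\le\Big(\sum\bar m_\tau\int q_\tau^{r'/2}\Big)^{1/r'}\le\ell^{1/r'} .
\end{equation}

\emph{Step 3: conclusion.} Let $f^O_\tau=\one_{\tau\in T_O}\chi_{\tau O}f_\tau$ and $f^\sharp=f-\sum_Of^O$.
Then
\[
\cS f=\sum_O\one_{X_O}\cS f^O+\sum_O\one_{X_O^c}\cS f^O+\cS f^\sharp .
\]
By (b) and H\"older's inequality,
$\|\cS f^O\|_p^p\le C_*^r\bar\delta^{r-1}\sum_\tau\bar m_\tau\int\chi_{\tau O}G_\tau^r$. The $X_O$ are
disjoint, so the first term has squared $L^p$ norm at most $C_*\bar\delta^{1/r'}$.

By (a), $|\cS f^O|^2\le3A_1H_O+O_r(4^{-M}\eps)$. Since $H_O^r\le2hH_O$ and there are $2^M$ sets $O$, the
second term has squared $L^p$ norm at most $\eps+C4^MA_1\mathcal L^{1/r}$.

By (a) again, $|\cS f^\sharp|^2\le3A_0H^\sharp+O_r(\eps)$, where
$H^\sharp=\sum|f_\tau^\sharp|^2*\nu_\tau\le2\cG$. On $Z$ we have $H^\sharp\le2\beta/\eta'$. On $X_{O'}$ we
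have $H^\sharp\le2\alpha+\sum_{O\ne O'}H_O$, so $\int_{Z^c}(H^\sharp)^r\le C(\eta+\mathcal L)$.

We choose $\eta$ with $A_0\eta^{1/r}\le\eps$. By \eqref{eq:out} and \eqref{eq:leak}, a large $J$ makes
$\mathcal L$ as small as needed. This proves the lemma with $C\eps$ in place of $\eps$, which suffices.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:dec}]
Consider separated families with at most $N$ caps, and let $K\le N$ be their best constant in
\eqref{eq:dec}. We claim that for every $\eps>0$, on this class,
\begin{equation}\label{eq:step}
P(A,\kappa)\quad\Longrightarrow\quad P\big(C_\eps(A+1),\ \kappa/2+\eps K\big),
\end{equation}
with $C_\eps$ independent of $N$, $A$ and $\kappa$.

Fix $\delta$ with $9C_*\delta^{1/r'}\le1/4$. Let $F^\partial$ be the sum over $\Theta^\partial$. Let
$F_\tau$ be the sum over the caps assigned to $\tau$, and $[F]_\tau$ the corresponding norm. By
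$P(A,\kappa)$ and truncation of the modulus, $F_\tau=f'_\tau+f''_\tau$ with
\[
|f_\tau'|,|f_\tau''|\le|F_\tau|,\qquad
|f_\tau'|^2\le\sum_{\theta\text{ assigned to }\tau}|F_\theta|^2*\nu_\theta,\qquad
\|f_\tau''\|_p^2\le\kappa[F]_\tau .
\]
Then $[f']\le K[F]$, $[f'']\le\kappa[F]$ and $\bar\delta^{1/r'}[f'']\le\delta^{1/r'}\kappa[F]$. Since
$\phi_\tau*F_\tau=F_\tau$,
\[
\Big|\sum F_\theta\Big|^2\le3|F^\partial|^2+3|\cS f'|^2+3|\cS f''|^2 .
\]
We apply tameness of $\Theta^\partial$ to the first term, (a) to the second, and Lemma \ref{l:narrow} to
the third, all with a small error $\eps'$. In $\beta$ we may replace $f_\tau''$ by $F_\tau$. We then apply
Lemma \ref{l:broad}, with error $\eps''$, to the functions $\bar m_{\tau_i}^{-1/2}F_{\tau_i}$ for each
transverse tuple. Summing over the tuples with their weights produces measures of bounded mass, and an
error at most $n\eps''K\sum_\tau[F]_\tau\le n\eps''K[F]$. The total error is at most
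\[
\big(3\eps'(1+K+\kappa)+\kappa/4+C_{\eps'}\eps''K\big)[F] .
\]
Choosing $\eps'$ and then $\eps''$ small proves \eqref{eq:step}.

Property $P(0,K)$ holds by the definition of $K$. So \eqref{eq:step} with $\eps=1/4$ gives
$K\le C+3K/4$, and $K$ is bounded independently of $N$. Now start from $P(0,K)$ and iterate
\eqref{eq:step}. After a number of steps depending only on $\eps$ we reach $P(A,3\eps K)$, with $A$
independent of $N$.
\end{proof}

\end{document}
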